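\documentclass[a4paper,11pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\KK}{\mathcal K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\sech}{sech}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Nonlinear stability for the Whitham equation]{Nonlinear stability of traveling waves for the Whitham equation}
\author{Claude}
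\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the periodic and solitary waves on the global bifurcation branch of the Whitham equation are orbitally stable for all time, from zero amplitude up to the first critical point of the momentum. The result is unconditional: perturbations need only be small in $L^2$, and solutions are followed through wave breaking as entropy solutions. If the critical point is a maximum, the waves just beyond it are nonlinearly unstable. All waves close to the highest one are nonlinearly unstable. With at most finitely many exceptions, none of small amplitude, the solitary waves before the critical point are also asymptotically stable. The proofs rest on pointwise bounds for entropy solutions, and on the fact that shocks slower than the wave decrease its Lyapunov functional.
\end{abstract}

\maketitle

\section{Introduction}
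\noindent
The Whitham equation,
\begin{equation}\label{eq:whit}
u_t+(u^2)_x+K*u_x=0,
\end{equation}
is a shallow-water model in which each linear mode travels with the speed it has in the water-wave problem. In non-dimensional variables $u(t,x)$ is the surface elevation, and $K$ has the Fourier transform
\[
m(\xi):=\sqrt{\tfrac{\tanh\xi}{\xi}}.
\]
Whitham \cite{Wh} proposed it because the Korteweg--de Vries (KdV) equation has neither breaking nor highest waves. Both are now known to occur in \eqref{eq:whit}. Breaking was proved in \cite{Hur,SW}. Ehrnstr\"om and Kalisch \cite{EK} constructed a global branch of periodic traveling waves, Ehrnstr\"om and Wahl\'en \cite{EW} showed that it leads to a highest, cusped wave, and Truong, Wahl\'en and Wheeler \cite{TWW} did the same for solitary waves. The exact form of the cusp is given in \cite{EMV}.

Much less is known about which of these waves persist under the evolution. The computations in \cite{EK} suggested orbital stability. Later ones indicate that stability is lost where the momentum attains its maximum along the branch \cite{CH}; see \cite{Ca} for computations on near-extreme waves and \cite{Sa} for the corresponding phenomenon in Stokes waves. The rigorous theory has focused on small waves. For solitary waves, spectral stability is proved in \cite{StW}, and stability of a set of constrained minimizers in \cite{EGW}. The latter result is conditional: it holds as long as the solution exists and obeys an a priori Sobolev bound. This restriction reflects a real obstacle. The conserved quantities of \eqref{eq:whit} control no derivative, and there is no global theory of smooth solutions near any wave.

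In this paper we allow the solutions to break. We work with entropy solutions, which exist for all time and agree with the classical solution as long as there is one. For every period, including the solitary case, and for \emph{every} entropy solution, we prove the following.
\begin{itemize}
\item[(i)] A smooth wave is orbitally stable in $L^2$, for all time, if a certain constrained eigenvalue $\gamma$ is positive. It is nonlinearly unstable if $\gamma$ is negative (Theorem~\ref{thm:criterion}).
\item[(ii)] All waves on the global branch before the first critical point of the momentum are stable. If that point is a maximum, stability is lost there. Waves near the highest one are unstable (Theorem~\ref{thm:branch}).
\item[(iii)] The solitary waves before that critical point are asymptotically stable, with at most finitely many exceptions, none of small amplitude (Proposition~\ref{prop:finite} and Theorem~\ref{thm:asymptotic}).
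\end{itemize}
To our knowledge, neither unconditional orbital stability nor asymptotic stability was previously known for any nonconstant Whitham wave. Periodic waves are perturbed within their own period; under long modulations even small waves can be unstable \cite{HJ}.

The classical energy method \cite{Be,GSS} needs conserved quantities, and shocks destroy the conservation of both $Q=\frac12\int u^2$ and the Hamiltonian $E$. However, $\lambda Q-E$ is nonincreasing as long as $u\le\lambda/2$. The crest of a smooth wave of speed $\mu$ lies strictly below $\mu/2$, so one may take $\lambda<\mu$, and this margin makes the usual Lyapunov functional monotone. The main difficulty is to keep $u$ below $\lambda/2$. There is no maximum principle, and the dispersive term has positive order, so the entropy theories of \cite{BN,MX} do not apply. We show instead that closeness in $L^2$ implies uniform closeness. The proof combines a truncated form of the regularizing estimate for the Burgers equation from \cite{GP,GJO} with De Giorgi's iteration, which was applied to scalar conservation laws in \cite{Si}.

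Section~\ref{sec:prel} fixes the notions of wave and of solution. Section~\ref{sec:point} contains the pointwise bounds and, to make the paper self-contained, a short existence proof. The results (i), (ii) and (iii) are proved in Sections~\ref{sec:orbital}, \ref{sec:branch} and~\ref{sec:asymptotic}, respectively.

\section{Some preliminaries}\label{sec:prel}
Fix a period $P\in(0,\infty]$, on which constants may depend. Let $X=\R/P\Z$ if $P<\infty$ and $X=\R$ if $P=\infty$. We write $\|\cdot\|$ and $\ip\cdot\cdot$ for the norm and inner product of $L^2(X)$. Periodic functions are also regarded as functions on $\R$, and pairings with compactly supported test functions are taken over $\R$. The mean value of $f$ is $[f]$, with $[f]:=0$ if $P=\infty$, and $f^h(x):=f(x+h)$. We put
\[
Q(u):=\frac12\int_X u^2\,dx,\qquad E(u):=\int_X\Big(\frac12\,u\,K*u+\frac13u^3\Big)dx .
\]
If $\KK$ is a compact quadratic form on a Hilbert space and $\epsilon>0$, then
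\begin{equation}\label{eq:compact}
|\KK(v)|\le\epsilon\|v\|^2+\sum\nolimits_j|\ip v{\psi_j}|^2
\end{equation}
for finitely many $\psi_j$, which may be taken from any given dense subspace.

\subsection*{\sc The kernel}
The following facts are from \cite{EW}. The kernel $K$ is even and positive, $K'<0$ on $(0,\infty)$, and the periodization $K_P$ (with $K_\infty=K$) is strictly decreasing on $(0,P/2)$. The difference $K(x)-(2\pi|x|)^{-1/2}$ is smooth. At infinity, $K$ and its derivatives are $O(e^{-b|x|})$ for every $b<\pi/2$. Finally,
\begin{equation}\label{eq:stieltjes}
m(\xi)=\int_{(0,\infty)}\frac{d\varsigma(t)}{t+\xi^2}
\end{equation}
for a positive measure $\varsigma$. Note that $\int Ke^{bx}dx=m(ib)$ for $|b|<\pi/2$, and that $\int|xK'|\,dx=\int K\,dx=1$.

Let $L:=K*$ and $\D:=\partial_xL$. The operator $\D$ is skew-adjoint and of order $\frac12$. For Lipschitz $\theta$, the commutator $[\theta,\D]$ has the kernel $K'(x-y)(\theta(x)-\theta(y))$, so its norm on $L^2(\R)$ is at most $\|\theta'\|_\infty$. We define
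\[
\CC_\theta(v):=-\iint K'(x-y)\big(\theta(x)-\theta(y)\big)v(y)\overline{v(x)}\,dx\,dy ,
\]
which equals $-2\re\ip{\D v}{\theta v}$ when $v$ is regular enough.

\subsection*{\sc Traveling waves}
The function $\varphi(x-\mu t)$ solves \eqref{eq:whit} if
\begin{equation}\label{eq:steady}
\mu\varphi-\varphi^2-L\varphi=0 .
\end{equation}
A \emph{Whitham wave} is an even solution $\varphi\in H^\infty(X)$ with $\varphi'<0$ on $(0,P/2)$ and $\varphi(0)<\mu/2$. Here $\mu>0$, and $\mu>1$ if $P=\infty$. If $P<\infty$, integration of \eqref{eq:steady} shows that $\mu\neq1$.

\begin{theorem}[Global branch, \cite{EK,EW,TWW,EMV}]\label{thm:known}
There is a continuous curve of Whitham waves $(0,\infty)\ni s\mapsto(\varphi_s,\mu_s)\in H^1(X)\times\R$ with the following properties.
\begin{itemize}
\item[(a)] As $s\to0$ one has $\|\varphi_s\|_\infty\to0$. If $P<\infty$, then also $\mu_s\to m(2\pi/P)$, and $\varphi_s/\|\varphi_s\|$ tends to a multiple of $\cos(2\pi x/P)$.
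\item[(b)] Along some sequence $s_n\to\infty$ the waves converge locally uniformly to a \emph{highest wave}, a solution $(\varphi,\mu)$ of \eqref{eq:steady} with $\frac\mu2-\varphi(x)=(\sqrt{\pi/8}+o(1))|x|^{1/2}$ as $x\to0$.
\end{itemize}
\end{theorem}

To a Whitham wave we associate
\[
W:=\mu-2\varphi,\qquad \LL:=W-L,\qquad \A:=\partial_x\LL .
\]
Then $\LL\varphi'=0$, $\LL\varphi=-\varphi^2$ and $\LL1=\mu-1-2\varphi$. Since $\inf W>0$ and $L$ gains half a derivative, any $L^2$-solution of $\LL f=g$ or $(\lambda-\A)f=g$ with $g\in H^\infty$ belongs to $H^\infty$. Let $N:=\spn(\varphi,1)$ if $P<\infty$ and $N:=\spn(\varphi)$ if $P=\infty$, and define
\begin{equation}\label{eq:gamma}
\gamma(\varphi):=\inf\big\{\ip{\LL v}v: v\text{ even},\ v\perp N,\ \|v\|=1\big\}.
\end{equation}

\begin{lemma}[Linearization]\label{lem:lin}
Let $\varphi$ be a Whitham wave.
\begin{itemize}
\item[(i)] $\LL$ is a compact perturbation of a positive definite operator on $L^2(X)$.
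\item[(ii)] On odd functions $\LL\ge0$, with kernel spanned by $\varphi'$.
\item[(iii)] Let $P=\infty$, $0<b<\pi/2$ and $m(ib)<\mu$. Then $\varphi=O(e^{-b|x|})$, and the same holds for every bounded $f$ with $\LL f=O(e^{-b|x|})$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $P<\infty$, then $L$ is compact. If $P=\infty$, write $\LL=\omega(\mu-L)\omega+(\omega L\omega-L)$ with $\omega=(W/\mu)^{1/2}$, and note that $(\omega-1)L$ is compact.

(ii) The kernel $k(x,y)=K_P(x-y)-K_P(x+y)$ is positive on $(0,P/2)^2$. For odd $v=z\varphi'$, the identity $\LL\varphi'=0$ gives
\[
\ip{\LL v}v=\iint_{(0,P/2)^2}k(x,y)\varphi'(x)\varphi'(y)\,|z(x)-z(y)|^2\,dx\,dy .
\]

(iii) Let $m(ib)<\tilde\mu<\mu$. As $\varphi$ vanishes at infinity, both $f$ and $\varphi$ satisfy an inequality $\tilde\mu|f|\le K*|f|+Ce^{-b|x|}$. Iterate it, using $K*e^{-b|\cdot|}\le m(ib)e^{-b|\cdot|}$ and $\tilde\mu>1$.
\end{proof}

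By differentiating \eqref{eq:steady}, one extends (iii) to all derivatives of $\varphi$ in $x$ and in the parameter of a smooth family, with locally uniform constants.

\subsection*{\sc Entropy solutions}
An \emph{entropy} is a convex function $\eta$ with Lipschitz derivative. Its flux $q$ satisfies $q'(a)=2a\eta'(a)$. An \emph{entropy solution} with data $u_0$ is a bounded, weakly continuous map $u\colon[0,\infty)\to L^2(X)$ such that $\|u(t)-u_0\|\to0$ as $t\to0$,
\[
\sup_{x_0\in\R}\int_0^T\|u(t)\|^2_{H^{1/4}(x_0-1,x_0+1)}\,dt<\infty\qquad\text{for all }T<\infty,
\]
and
\begin{equation}\label{eq:entropy}
e_\eta(\psi):=\iint\big(\eta(u)\psi_t+q(u)\psi_x\big)\,dx\,dt-\int\ip{\D u}{\psi\eta'(u)}\,dt\ \ge0
\end{equation}
for all entropies and all $0\le\psi\in C_c^\infty((0,\infty)\times\R)$. The regularity assumption gives the last term a meaning, as a pairing of $H^{-1/4}$ with $H^{1/4}$. It also implies $u\in L^3_{\rm loc}$, since $H^{1/4}\subset L^4$. The choices $\eta(a)=\pm a$ show that $u$ is a weak solution. Hence $u$ is Lipschitz in time with values in $H^{-2}$, and $[u]$ is constant. We neither claim nor need that entropy solutions are unique.

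\section{Pointwise bounds for entropy solutions}\label{sec:point}
In this section $u$ is an entropy solution and $M\ge\sup_t\|u(t)\|$.

\subsection*{\sc Regularity}
Let $g\in C^2(\R)$ satisfy $0\le g'\le1$, and let $\eta$ be an entropy with
\[
\eta''\ge(g')^2+|g''|\osc g,
\]
where $0\cdot\infty=0$. Put
\[
F(a,b):=\tfrac12\big(g(a)-g(b)\big)_+^2,\qquad G(a,b):=\iint_{b<\zeta<\xi<a}2\xi\,g'(\xi)g'(\zeta)\,d\zeta\,d\xi .
\]
With $F$, $G$ and their derivatives evaluated at $(u,u^z)$, let
\[
R(z):=\iint(\psi_tF+\psi_xG)\,dx\,dt-\int\big(\ip{\D u}{\psi F_a}+\ip{\D u^z}{\psi F_b}\big)\,dt .
\]
For $g(a)=a$, the next lemma is a local form of the identity in \cite{GP,GJO}.

\begin{lemma}[Two-point estimate]\label{lem:two}
For every test function $\psi\ge0$ and every $h\in\R$,
\[
\iint\psi\,\big(g(u)-g(u^h)\big)_+^3\,dx\,dt\le3|h|\sup_{|z|\le|h|}\big(|R(z)|+e_\eta(\psi)+e_\eta(\psi^{-z})\big).
\]
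\end{lemma}

\begin{proof}
Define $\tilde G$ like $G$, with $2\zeta$ in place of $2\xi$. Then $G_a=2aF_a$ and $\tilde G_b=2bF_b$. Since $\xi-\zeta\ge g(\xi)-g(\zeta)$ for $\xi>\zeta$, we have $G-\tilde G\ge\frac13(g(a)-g(b))_+^3$. The function
\[
J(z):=\iint\psi\,(G-\tilde G)(u,u^z)\,dx\,dt
\]
is continuous and $J(0)=0$. It therefore suffices to prove that, as distributions,
\begin{equation}\label{eq:J}
|J'(z)+R(z)|\le e_\eta(\psi)+e_\eta(\psi^{-z}).
\end{equation}

We double the variables as in \cite{Kr}. By the choice of $\eta$, the two functions $H(a,b)=\pm F(a,b)+\eta(a)+\eta(b)$ are entropies in each variable separately. Take the test function $\psi(t,x)\theta(y-x)\omega_\epsilon(t-s)$, where $0\le\theta\in C_c^\infty(\R)$ and $\omega_\epsilon$ is a mollifier. Apply \eqref{eq:entropy} in $(t,x)$ with the entropy $H(\cdot,u(s,y))$, and in $(s,y)$ with $H(u(t,x),\cdot)$. Integrate over the remaining variables and add. The terms containing $\omega_\epsilon'$ cancel.

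In the two dispersive terms, $\D u$ is paired with compactly supported functions which are bounded in $L^2_tH^{1/4}_x$, because $H_a$ and $H_b$ are Lipschitz. As $\epsilon\to0$ these converge in $L^2_{t,x}$, hence weakly in $L^2_tH^{1/4}_x$. The other terms converge because $u\in L^3_{\rm loc}$. With $z=y-x$, the limit reads
\[
\pm\int(\theta R-\theta'J)\,dz+\int\theta(z)\big(e_\eta(\psi)+e_\eta(\psi^{-z})\big)\,dz\ge0,
\]
which is \eqref{eq:J}.
\end{proof}

\begin{lemma}[Regularity]\label{lem:reg}
For all $t_0\ge0$, $x_0\in\R$ and $0<|h|\le1$,
\[
\int_{t_0}^{t_0+1}\!\!\int_{x_0}^{x_0+1}\Big(\frac{|u^h-u|^3}{|h|}+|u|^{24/5}\Big)dx\,dt\le C(M).
\]
\end{lemma}

\begin{proof}
Let $B$ be the supremum over $x_0$ and $h$ of the integral of the first term, and let
\[
Y:=\sup_{x_0}\int_{t_0}^{t_0+1}\|u\|^2_{H^{1/4}(x_0-1,x_0+1)}dt<\infty .
\]
Use Lemma~\ref{lem:two}, for both signs of $h$, with $g(a)=a$, $\eta(a)=a^2/2$ and $\psi=\psi_1(t)\psi_2(x-x_0)$. Here $\psi_2=1$ on $[-2,2]$, and $\psi_1$ increases to the indicator function of $(t_0,t_0+1)$ with total variation $2$. The terms with $\psi_t$ are $O(M^2)$. Those with $\psi_x$ are $O(MY)$, since locally $\int|u|^3\le\|u\|_{L^2}\|u\|_{L^4}^2$. The dispersive terms are $O(M^2+Y)$. Thus $B\le C(1+Y)$. Conversely, the difference characterization of $H^{1/4}$ and H\"older's inequality give
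\[
Y\le CM^2+C\int_0^1h^{-3/2}(Bh)^{2/3}\,dh\le C(1+B^{2/3}).
\]
Hence $B\le C(M)$. For the Littlewood--Paley projections $\Delta_j$, $j\ge0$, in $x$ and a spatial cutoff $\chi$, this implies
\begin{equation}\label{eq:LP}
\|\Delta_j(\chi u)\|_{L^3((t_0,t_0+1)\times\R)}\le C2^{-j/3}.
\end{equation}
By Bernstein's inequality $\chi u$ is bounded in $L^3_tL^{30}_x$, and $\int|w|^{24/5}dx\le\|w\|_{L^{30}}^3\|w\|_{L^2}^{9/5}$.
\end{proof}

\begin{proposition}[Existence]\label{prop:exist}
Every $u_0\in L^2(X)$ is the data of an entropy solution.
\end{proposition}

\begin{proof}
Mollify $u_0$ and put $\nu u_{xx}$, $0<\nu\le1$, on the right-hand side of \eqref{eq:whit}. Since $\D$ drops out of all $H^k$ energy estimates, there is a global smooth solution, as for the viscous Burgers equation. It satisfies $\|u(t)\|^2+2\nu\int_0^t\|u_x\|^2\le\|u_0\|^2$. For $g(a)=a$ and $w=u-u^z$, the chain rule gives
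\[
J'(z)+R(z)=-\nu\iint\psi\,w_+w_{xx}\,dx\,dt
\]
in place of \eqref{eq:J}. After an integration by parts, the right-hand side is $O(\|u_0\|^2)$. Thus Lemma~\ref{lem:reg} holds uniformly in $\nu$.

The solutions are therefore bounded in $L^2_{\rm loc}H^s_{\rm loc}$ for $s<\frac13$, and they are equi-Lipschitz in $H^{-2}$. By the Aubin--Lions lemma, a sequence converges in $L^2_{\rm loc}H^{1/4}_{\rm loc}$, in $L^3_{\rm loc}$, and weakly in $L^2(X)$ at each time. Along it, $\D u$ converges in $L^2_{\rm loc}H^{-1/4}_{\rm loc}$ and $\psi\eta'(u)$ converges weakly in $L^2_tH^{1/4}_x$. The viscous entropy inequalities thus yield \eqref{eq:entropy}. Strong continuity at $t=0$ follows from weak continuity and $\|u(t)\|\le\|u_0\|$.
\end{proof}

\subsection*{\sc The height}
Let $Z_r:=(t_0-r,t_0+r)\times(x_0-r,x_0+r)$, where $0<r\le\min(1,t_0)$.

\begin{lemma}[Level sets]\label{lem:dg}
For each $\sigma>0$ there is $\epsilon_0=\epsilon_0(M,\sigma,r)>0$ such that, for $|k|\le M$,
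\[
|\{u>k\}\cap Z_r|\le\epsilon_0\quad\Longrightarrow\quad u\le k+\sigma\ \text{ a.e. in }Z_{r/2}.
\]
The analogous lower bound holds as well. Both statements are uniform when $\D$ is replaced by $\kappa\D$ with $|\kappa|\le1$.
\end{lemma}

\begin{proof}
All estimates of dispersive terms, here and above, are in absolute value, which gives the uniformity in $\kappa$. The lower bound then follows by considering $-u(t,-x)$, which solves the equation with $-\kappa$.

Put $k_n=k+\sigma(1-2^{-n})$, $l_n=k+\sigma(2+2^{-n})$ and $T_n(a)=\min(\max(a,k_n),l_n)$. Let $Z^n=Z_{r_n}$, where $r_n=r(1+2^{-n})/2$, and define
\[
\alpha_n:=|\{u>k_n\}\cap Z^n|,\qquad\beta_n:=\sup_{h\ne0}\frac1{|h|}\iint|T_n(u^h)-T_n(u)|^3\,dx\,dt .
\]
The integral is over those $(t,x)\in Z^n$ for which $(t,x+h)\in Z^n$. Both sequences are nonincreasing. In this proof, $\lesssim$ denotes inequality up to a factor $C^{n+1}$, with $C=C(M,\sigma,r)$.

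Choose $g$ vanishing below $k_n$ and constant above $l_n$, with $g'=1$ on $[k_{n+1},l_{n+1}]$ and $|g''|\lesssim1$. Let $\eta$ and $q$ vanish below $k_n$, with $\eta''=\Lambda\mathbf 1_{[k_n,l_n]}$, where $1\le\Lambda\lesssim1$ is large enough for Lemma~\ref{lem:two}. Let $\psi$ be supported in $Z^{n+1}$ and equal to $1$ on $Z^{n+2}$, with $|\nabla\psi|\lesssim1$. Finally, let $|z|\le d:=r_{n+2}-r_{n+3}=(r_n-r_{n+1})/4$.

\smallskip
\noindent{\sc The dispersive terms.}
After a translation, each dispersive term in $R(z)$, $e_\eta(\psi)$ and $e_\eta(\psi^{-z})$ has the form $\int\ip{\D u}f\,dt$. Here $f$ is a translate of $\psi$ times a Lipschitz function of $T_n(u)$ and $T_n(u^{\pm z})$, and it vanishes outside a set of measure $2\alpha_n$. We have $|f|\lesssim1$ and
\[
\|f^h-f\|^3_{L^3_{t,x}}\lesssim|h|(\alpha_n+\beta_n).
\]
For $|h|\le d$ this follows from the definition of $\beta_n$, and for $|h|>d$ from $1/d\lesssim1$. By H\"older's inequality,
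\[
\|\Delta_jf\|_{L^{3/2}_{t,x}}\lesssim\min\big\{\alpha_n^{2/3},\,2^{-j/3}\alpha_n^{1/3}(\alpha_n+\beta_n)^{1/3}\big\}.
\]
Let $\chi=1$ on $[x_0-2,x_0+2]$. The contribution of $(1-\chi)u$ is $\lesssim\alpha_n$. Since $\D$ has order $\frac12$, \eqref{eq:LP} gives
\[
\int|\ip{\D u}f|\,dt\lesssim\alpha_n+\sum_{j\ge0}2^{j/6}\|\Delta_jf\|_{L^{3/2}_{t,x}}\lesssim\alpha_n^{1/2}(\alpha_n+\beta_n)^{1/6}.
\]

\smallskip
\noindent{\sc The iteration.}
The remaining terms are $\lesssim\iint_{\{u>k_n\}\cap Z^n}(1+u^2)\lesssim\alpha_n^{7/12}$, by the $L^{24/5}$-bound. Set
\[
\omega_n:=\alpha_n^{1/2}(\alpha_n+\beta_n)^{1/6}+\alpha_n^{7/12}.
\]
Lemma~\ref{lem:two} yields $\beta_{n+2}\lesssim\omega_n$, the range $|h|>d$ again being trivial. Next use \eqref{eq:entropy} with $\psi$ cut off at time $t$. This gives $\int\psi\eta(u(t))\,dx\lesssim\omega_n$ for almost every $t$. Almost every time slice of $\{u>k_{n+2}\}\cap Z^{n+2}$ thus has length at most some $\ell\lesssim\omega_n$.

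Suppose that $2\ell\le d$. At almost every point of $\{u>k_{n+3}\}\cap Z^{n+3}$ we then have $u^h\le k_{n+2}$ for at least half of all $h\in(0,2\ell)$. Averaging over $h$ gives $\alpha_{n+3}\lesssim\ell\beta_{n+2}\lesssim\omega_n^2$. If $2\ell>d$, then $\alpha_{n+3}\le2\ell\le4\ell^2/d\lesssim\omega_n^2$ as well. With $A_n:=\alpha_n^{1/2}+\beta_n$ we have shown that
\[
A_{n+3}\lesssim\omega_n\lesssim A_n^{7/6}.
\]
By Lemma~\ref{lem:reg} $\beta_0\le C$, so $A_3\le C\epsilon_0^{1/2}$. For small $\epsilon_0$, the superlinear recursion forces $A_{3n}\to0$.
\end{proof}

\begin{theorem}[Pointwise bounds]\label{thm:point}
Let $u$ be an entropy solution with $\sup_t\|u(t)\|\le M$.
\begin{itemize}
\item[(i)] For all $t>0$ one has $\|u(t)\|_\infty\le\max\{1,CM,1/t\}$, with $C=C(P)$.
\item[(ii)] For each $\sigma>0$ there is $\epsilon=\epsilon(M,\sigma)>0$ with the following property. If $t_0\ge1$, $\|w\|_{W^{1,\infty}(Z_1)}\le M$ and $\|u-w\|_{L^2(Z_1)}\le\epsilon$, then $|u-w|\le\sigma$ in $Z_{1/2}$.
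\end{itemize}
\end{theorem}

\begin{proof}
By weak continuity, bounds valid for almost all times hold for all times.

(i) For $\lambda\ge1$, the function $U=\lambda^{-1}u(t/\lambda,x)$ solves the equation with $\kappa=1/\lambda$, and $\|U(t)\|\le M/\lambda$. If $\lambda\ge CM$, Chebyshev's inequality and Lemma~\ref{lem:dg}, with $r=1$ and $|k|=\sigma=\frac12$, give $|U|\le1$ for $t\ge1$.

(ii) Cover $Z_{1/2}$ by squares so small that $w$ oscillates by at most $\sigma/3$ on their doubles. On each doubled square apply Lemma~\ref{lem:dg}, with $\sigma/3$ in place of $\sigma$, to the levels $\sup w+\sigma/3$ and $\inf w-\sigma/3$.
\end{proof}

\subsection*{\sc Monotone quantities}
The next lemma is a weighted form of the relative entropy inequality \cite{Da}.

\begin{lemma}[Relative energy]\label{lem:rel}
Let $w(t,x)$ be Lipschitz, with $w$, $w_x$ and $w_t$ bounded in $L^2(X)$. Put $v=u-w$ and $f=-w_t-(w^2)_x-\D w$. Let $\theta(t,x)\ge0$ be bounded and Lipschitz, with $\theta\equiv1$ if $P<\infty$. Then, as distributions on $t>0$,
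\[
\frac d{dt}\int\theta v^2dx\le\int\big(\theta_t+(2w+\tfrac43v)\theta_x-2w_x\theta\big)v^2dx+\CC_\theta(v)+2\int\theta fv\,dx .
\]
\end{lemma}

\begin{proof}
Subtract $2w$ times the weak equation from \eqref{eq:entropy} with $\eta(a)=a^2$. Using the definition of $f$, one obtains
\[
(v^2)_t+\big(2wv^2+\tfrac43v^3\big)_x+2w_xv^2+2v\D v\le2fv .
\]
This proves the claim for compactly supported $\theta$, and on the torus. On the line the restriction on the support is removed by dominated convergence, using Theorem~\ref{thm:point}\,(i).
\end{proof}

By weak lower semicontinuity, the inequality may be integrated from almost every $s>0$ to every $t>s$. When $\theta\equiv1$, one may also take $s=0$. With $w=0$ we see that $Q(u)$ is nonincreasing outside a null set of times, and that $M=\|u_0\|$ is allowed above.

\begin{remark}
Take for $w$ a classical solution in $C([0,T);H^s)$, $s>\frac32$. Gr\"onwall's inequality shows that every entropy solution with the same data equals $w$ on $[0,T)$. By Theorem~\ref{thm:point}\,(i), no classical solution blows up in height.
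\end{remark}

\begin{lemma}[Hamiltonian]\label{lem:ham}
If $u\le\lambda/2$ on $(t_1,t_2)\times X$, where $t_1>0$, then $\lambda Q(u)-E(u)$ is nonincreasing on $(t_1,t_2)$ outside a null set.
\end{lemma}

\begin{proof}
On the bounded range of $u$, the function $\eta(a)=\lambda a^2/2-a^3/3$ agrees with an entropy. Let $\chi(x)$ be a cutoff with $\|\chi'\|_\infty\le\epsilon$; on the torus take $\chi=1$. By \eqref{eq:entropy} and the commutator bound,
\[
\frac d{dt}\int\chi^2\eta(u)\,dx\le\ip{\D u}{\chi^2u^2}+O(\epsilon).
\]
The function $w=\chi u\in L^2_tH^{1/4}_x$ satisfies $w_t=-(\chi u^2)_x-\D w+O_{L^2}(\epsilon)$, which belongs to $L^2_tH^{-3/4}_x$. Since $Lw\in L^2_tH^{3/4}_x$, we may compute
\[
\frac d{dt}\frac12\ip w{Lw}=\ip{w_t}{Lw}=\ip{\D w}{\chi u^2}+O(\epsilon)=\ip{\D u}{\chi^2u^2}+O(\epsilon).
\]
Subtract, and let $\chi\to1$ and $\epsilon\to0$.
\end{proof}

\section{Orbital stability and instability}\label{sec:orbital}
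Given a Whitham wave $\varphi$ and an entropy solution $u$, let
\[
d(t):=\inf_{y\in\R}\|u(t)-\varphi(\cdot-y)\| .
\]

\begin{theorem}[Stability criterion]\label{thm:criterion}
Let $\varphi$ be a periodic or solitary Whitham wave.
\begin{itemize}
\item[(i)] Suppose that $\gamma(\varphi)>0$. There are $\delta_0,C>0$ such that every entropy solution with $\delta:=\|u_0-\varphi\|\le\delta_0$ satisfies
\[
\sup_{t\ge0}d(t)\le C\delta .
\]
Moreover, $\sup_{t\ge1}\inf_y\|u(t)-\varphi(\cdot-y)\|_\infty\to0$ as $\delta\to0$, uniformly in $u$.
\item[(ii)] Suppose that $\gamma(\varphi)<0$. There are $\epsilon_1>0$ and data converging to $\varphi$ in every $H^k(X)$ for which all entropy solutions satisfy $\sup_td(t)\ge\epsilon_1$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of {\rm(i)}]
Lemma~\ref{lem:rel} with $\theta=1$ gives
\begin{equation}\label{eq:gronwall}
\|u(t)-\varphi(\cdot-y-\mu(t-s))\|\le e^{C(t-s)}\|u(s)-\varphi(\cdot-y)\|
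\end{equation}
for $s=0$ and almost every $s>0$, for all $t\ge s$, and, by density, for all $y$.

Assume that $d\le\epsilon$ on $[0,T]$ for some $T\ge0$, and let $1\le t\le T+2$. By \eqref{eq:gronwall}, $u$ stays within distance $C\epsilon$ of a single traveling wave during $[t-1,t+1]$. Theorem~\ref{thm:point}\,(ii) then provides $y$ with
\begin{equation}\label{eq:close}
\|u(t)-\varphi(\cdot-y)\|\le C\epsilon,\qquad\|u(t)-\varphi(\cdot-y)\|_\infty\le\sigma(\epsilon),
\end{equation}
where $\sigma(\epsilon)\to0$ as $\epsilon\to0$, independently of $T$. Two translates of $\varphi$ which are close in $L^2$ are uniformly close. We may therefore take $y$ to minimize the $L^2$-distance, and then $v:=u(t,\cdot+y)-\varphi$ is orthogonal to $\varphi'$.

For a large constant $A$, let
\[
V(u):=(\mu Q-E)(u)-(\mu Q-E)(\varphi)+A\big(Q(u)-Q(\varphi)\big)^2+A[u-\varphi]^2 .
\]
By \eqref{eq:steady},
\[
V(u(t))=\tfrac12\ip{\LL v}v+A\ip v\varphi^2+A[v]^2+O\big((\|v\|_\infty+\|v\|)\|v\|^2\big).
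\]
Lemma~\ref{lem:lin} and $\gamma>0$ show that $\LL$ is coercive on the orthogonal complement of $N+\R\varphi'$. We fix $A$ so that the quadratic part of $V$ is coercive on $\{\varphi'\}^\perp$. For small $\epsilon$ it follows that
\begin{equation}\label{eq:coercive}
C^{-1}d(t)^2\le V(u(t))\le Cd(t)^2,\qquad1\le t\le T+2 .
\end{equation}

Now fix $\lambda$ with $2\varphi(0)<\lambda<\mu$. Since $[u]$ is constant in time,
\[
V(u)=(\lambda Q-E)(u)+\Big\{(\mu-\lambda)Q(u)+A\big(Q(u)-Q(\varphi)\big)^2\Big\}+\text{const}.
\]
By \eqref{eq:close} we may fix $\epsilon$ so small that $u\le\lambda/2$ and $2A|Q(u)-Q(\varphi)|\le\mu-\lambda$ on $[1,T+2]$. The first term is then nonincreasing by Lemma~\ref{lem:ham}. The term in braces is a nondecreasing function of the nonincreasing quantity $Q(u)$. Hence $V(u)$ is nonincreasing on $(1,T+2)$ outside a null set.

Together with \eqref{eq:coercive} and \eqref{eq:gronwall}, this gives $d\le C_1\delta$ on $[0,T+2]$, with $C_1$ independent of $T$. If $C_1\delta\le\epsilon$, induction from $T=0$ proves the first claim. The second is \eqref{eq:close} with $\epsilon=C_1\delta$.
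\end{proof}

\begin{proof}[Proof of {\rm(ii)}]
We find a growing mode from the even--odd structure, as in \cite{LZ}, and then use Grenier's method \cite{Gr}.

By Lemma~\ref{lem:lin}\,(i) and \eqref{eq:compact}, $\ip{\LL v}v\ge c_1\|v\|^2-\sum_j\ip v{\psi_j}^2$ with $c_1>0$ and $\psi_j\in H^1$. The nonnegative form $\ip{\LL w'}{w'}$ is therefore closed on $H^1_{\rm even}$. It defines a self-adjoint operator $B=-\partial_x\LL\partial_x$ on $L^2_{\rm even}$, whose kernel is $N$ by Lemma~\ref{lem:lin}\,(ii). Let $S=B^{1/2}$.

The same inequality shows that the form $\ip{\LL Sw}{Sw}$ on $H^1_{\rm even}$ is closed, bounded below, and nonnegative on a subspace of finite codimension. It takes negative values, because $\gamma<0$ and the range of $S$ is dense in $L^2_{\rm even}\cap N^\perp$. Hence $S\LL Sw=-\lambda^2w$ for some $\lambda>0$ and $w\ne0$. Then $e:=Sw\neq0$ satisfies $B\LL e=-\lambda^2e$, that is, $\A^2e=\lambda^2e$. As $\A e$ is odd, $\lambda e+\A e$ is a nonzero eigenfunction of $\A$ with eigenvalue $\lambda$.

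Positive eigenvalues are at most $\|\varphi'\|_\infty$, since $\ip{\A f}f=-\int\varphi'f^2$. Choose one, again called $\lambda$, which exceeds half of their supremum, and let $f_1$ be a real eigenfunction. For $z>0$,
\[
z-\A=\big(z-\partial_x(\mu-L)\big)\tfrac W\mu+(z+\D)\tfrac{2\varphi}\mu
\]
is an isomorphism $H^1\to L^2$ plus a compact operator. So $k\lambda-\A$ is invertible for $k\ge2$, and we may define $f_k\in H^\infty$ by $(k\lambda-\A)f_k=-\partial_x\sum_{i+j=k}f_if_j$. Fix $n$ with $n\lambda>\|\varphi'\|_\infty+1$, and put
\[
w(t,x):=\Big(\varphi+\sum_{k=1}^n(\delta e^{\lambda t})^kf_k\Big)(x-\mu t).
\]
As long as $\delta e^{\lambda t}\le\epsilon$, with $\epsilon$ small, we have $\|w_x\|_\infty\le\|\varphi'\|_\infty+1$, and $w$ solves \eqref{eq:whit} up to an error $O((\delta e^{\lambda t})^{n+1})$ in $L^2$. By Lemma~\ref{lem:rel}, every entropy solution with data $w(0)$ satisfies $\|u(t)-w(t)\|\le C(\delta e^{\lambda t})^{n+1}$. At the time when $\delta e^{\lambda t}=\epsilon$, a translate of $u(t)$ thus equals $\varphi+\epsilon f_1+O(\epsilon^2)$. Since $f_1\notin\R\varphi'$, we get $d(t)\ge c_2\epsilon$ for a fixed small $\epsilon$, with $c_2>0$ independent of $\delta$.
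\end{proof}

\section{Stability along the global branch}\label{sec:branch}
The \emph{momentum} of a wave is the Galilean invariant quantity
\[
I(\varphi):=Q(\varphi-[\varphi]).
\]
To relate $\gamma$ to $I$, we must exclude that $\gamma$ vanishes at a secondary bifurcation point.

\begin{lemma}[Transversality]\label{lem:trans}
Let $\varphi$ be a Whitham wave. If $h\in L^2(X)$ is even, $h\perp N$ and $\LL h$ is constant, then $h=0$.
\end{lemma}

\begin{proof}
Recall that $\LL1=\mu-1-2\varphi$. If $P<\infty$, this gives $\int\LL h=0$, so $\LL h=0$. If $P=\infty$, then $\LL h=0$, $h$ decays exponentially, and $0=\int\LL h=(\mu-1)\int h$. In both cases $h=v'$, where $v$ is odd, smooth, and periodic or exponentially decaying. We use the fact that $W'>0$ on $(0,P/2)$.

\smallskip
\noindent{\sc Solitary waves.}
Integration by parts and Plancherel's theorem give
\[
0=-2\ip{\LL v'}{xv}=\ip{\LL v}v+\int xW'v^2dx-\frac1{2\pi}\int\xi m'(\xi)|\hat v|^2d\xi .
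\]
All three terms are nonnegative, so $v=0$.

\smallskip
\noindent{\sc Periodic waves.}
Rescale the period to $2\pi$. By \eqref{eq:stieltjes}, the symbol of $L$ becomes $m_n=g(n^2)$, where $g(z)=\int(t+z)^{-1}d\tilde\varsigma(t)$ with $\tilde\varsigma\ge0$. Since $v(\pi)=0$, we may write $v=p\cos\frac x2$ with a smooth function $p=\sum_{n\ge0}a_n\sin(n+\frac12)x$. Then
\[
v=\frac12\sum_{n\ge1}(a_n+a_{n-1})\sin nx,\qquad v\tan\frac x2=\frac{a_0}2+\frac12\sum_{n\ge1}(a_n-a_{n-1})\cos nx .
\]
Multiplying $\LL v'=0$ by $v\tan\frac x2$ and integrating, we find
\begin{equation}\label{eq:tan}
\int_0^\pi(W+W'\sin x)\,p^2dx=\frac\pi2\sum_{n\ge0}\big((n+1)m_{n+1}-nm_n\big)a_n^2 .
\end{equation}
With $k=n(n+1)$,
\[
\frac{n+1}{t+(n+1)^2}-\frac n{t+n^2}=\frac{t-k}{t^2+(2k+1)t+k^2}\le\frac1{t+3k+1}.
\]
The right-hand side of \eqref{eq:tan} is therefore at most $\ip{g(A_1)p}p_{L^2(0,\pi)}$, where $A_1=-3\partial_x^2+\frac14$ has a Dirichlet condition at $0$ and a Neumann condition at $\pi$. It suffices to prove that $g(A_1)\le W$, since \eqref{eq:tan} then forces $p=0$.

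Lemma~\ref{lem:lin}\,(ii) says that $g(A_0)\le W$, where $A_0=-\partial_x^2$ with Dirichlet conditions. Let $S(x)=\int_0^x\sin^2\frac t2\,dt$, and define an increasing bijection $\tau$ of $[0,\pi]$ by $S(2\tau)=2S(x)$. Thus $\tau'\sin^2\tau=\sin^2\frac x2$. As $S(x)\le2S(x)\le S(2x)$, we have $x/2\le\tau\le x$. The inequality $S(x)\cos\frac x2\le\frac23\sin^3\frac x2$ shows that $S^{1/3}$ is concave on $[0,2\pi]$. Differentiating $S^{1/3}(2\tau)=2^{1/3}S^{1/3}(x)$, we obtain $\tau'\ge2^{-2/3}>3^{-1/2}$.

The map $T\colon z\sin\frac x2\mapsto(z\circ\tau^{-1})\sin x$ is unitary on $L^2(0,\pi)$. For $f=z\sin\frac x2$ with smooth $z$,
\[
\|(Tf)'\|^2-\|Tf\|^2=\int_0^\pi\frac{(z')^2}{(\tau')^2}\sin^2\frac x2\,dx\le3\int_0^\pi(z')^2\sin^2\frac x2\,dx=3\|f'\|^2-\tfrac34\|f\|^2 .
\]
Hence $T^*A_0T\le A_1$ as forms. Since $g$ is a positive combination of resolvents, it reverses operator inequalities, and
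\[
g(A_1)\le T^*g(A_0)T\le T^*WT=W\circ\tau\le W.\qedhere
\]
\end{proof}

\begin{lemma}[Small solitary waves]\label{lem:small}
Let $\varphi$ be a solitary Whitham wave with $\varphi(0)$ small enough. Then $\gamma(\varphi)>0$, the functions $\varphi'/\varphi$ and $\varphi''/\varphi$ are bounded, and $(\log\varphi)''<0$.
\end{lemma}

\begin{proof}
Let $a=\varphi(0)$. Since $L\varphi(0)<a$, we have $\mu-1<a$. Define $\varepsilon>0$ by $m(i\varepsilon)=\mu$, so that $\varepsilon^2=O(a)$. The only real zero of $1-m(\xi)=\xi^2/6+O(\xi^4)$ is the origin. For small $a$, the only zeros of $\mu-m$ in a fixed strip around $\R$ are therefore $\pm i\varepsilon$, and
\begin{equation}\label{eq:pole}
\frac1{\mu-m(\xi)}=\frac A{\xi^2+\varepsilon^2}+\hat R(\xi),\qquad A\to6\ \text{ as }a\to0 .
\end{equation}
Here $\hat R-\mu^{-1}-\mu^{-2}m$ is analytic and $O((1+|\xi|)^{-1})$ in the strip, uniformly in $a$. By Cauchy's estimates it is bounded in $H^1$ on the horizontal lines of a smaller strip. So $R$ is a measure with $\int e^{b_0|x|}d|R|\le C$ for a fixed $b_0>0$.

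Now $\varphi=\psi+R*\varphi^2$, where $\psi=\frac A{2\varepsilon}e^{-\varepsilon|\cdot|}*\varphi^2$ satisfies $|\psi'|\le\varepsilon\psi$ and $\psi''=\varepsilon^2\psi-A\varphi^2$. Convolution with $R$ is thus uniformly bounded in the norms $\sup|f|/\psi^2$ and $\sup|f|/(\psi+\delta)$, $\delta>0$. Estimate $\varphi$, $\varphi'$ and $\varphi''$ successively in the latter norm, absorb the terms carrying a factor $a$, and let $\delta\to0$. This gives
\[
\varphi=(1+O(a))\psi,\qquad\varphi'=O(\sqrt a)\psi,\qquad\varphi''=O(a)\psi .
\]
Consequently $\varphi''-\varepsilon^2\varphi+A\varphi^2=R*\big((\varphi^2)''-\varepsilon^2\varphi^2\big)=O(a)\varphi^2$. Multiply by $\varphi'$, which has one sign on $(0,\infty)$, and integrate from infinity. Uniformly in $x$ we obtain
\[
\varphi''=\varepsilon^2\varphi-(6+o(1))\varphi^2,\qquad(\varphi')^2=\varepsilon^2\varphi^2-(4+o(1))\varphi^3 .
\]
Hence $\varphi\varphi''-(\varphi')^2=-(2+o(1))\varphi^3<0$.

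These relations also show that $\Phi_\varepsilon:=\varepsilon^{-2}\varphi(\cdot/\varepsilon)$ tends to $\Phi_0=\frac14\sech^2\frac x2$ locally uniformly. By log-concavity, the convergence holds in $L^2\cap L^\infty$. Let $S_\varepsilon$ be the Fourier multiplier with symbol $\varepsilon(\mu-m(\varepsilon\xi))^{-1/2}$. By \eqref{eq:pole}, it converges in norm to $S_0=\sqrt6(1-\partial_x^2)^{-1/2}$. After rescaling and substituting $v=S_\varepsilon w$, the claim $\gamma>0$ means that $1-2S_\varepsilon\Phi_\varepsilon S_\varepsilon$ is coercive on even $w\perp S_\varepsilon\Phi_\varepsilon$. For $\varepsilon=0$ this is the classical fact behind the stability of the KdV soliton \cite{Be,We}: the form of $1-\partial_x^2-3\sech^2\frac x2$ is $H^1$-coercive on even functions orthogonal to $\sech^2\frac x2$. It persists for small $\varepsilon$ by norm convergence.
\end{proof}

\subsection*{\sc Exchange of stability}
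The derivative of \eqref{eq:steady} at a Whitham wave is $(h,\alpha)\mapsto\LL h+\alpha\varphi$. It is Fredholm of index one from $H^k_{\rm even}\times\R$ to $H^k_{\rm even}$, $k\ge1$. An element $h$ of its cokernel satisfies $\LL h=0$ and $h\perp\varphi$. If $P<\infty$, it also satisfies $(\mu-1)\int h=0$. So $h=0$ by Lemma~\ref{lem:trans}. Near every Whitham wave the even solutions therefore form an analytic curve. In this section a dot denotes the derivative along that curve in a regular parametrization, and a \emph{critical point of the momentum} is a wave at which $\dot I=0$.

\begin{theorem}[Stability along the branch]\label{thm:branch}
Let $P\in(0,\infty]$. The branch of Theorem~\ref{thm:known} contains a first critical point $\varphi_{s_*}$ of the momentum, with $0<s_*<\infty$.
\begin{itemize}
\item[(i)] All waves $\varphi_s$ with $s<s_*$ have $\gamma>0$ and are orbitally stable. They form an analytic arc along which $I$ increases from $0$ to $I(\varphi_{s_*})$.
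\item[(ii)] If $I$ has a local maximum at $\varphi_{s_*}$, the waves immediately beyond it have $\gamma<0$ and are unstable.
\item[(iii)] All waves sufficiently close to a highest wave, in speed and locally uniformly, have $\gamma<0$ and are unstable.
\item[(iv)] If $P=\infty$, then $\LL$ is invertible on even functions for $s\le s_*$. The arc and its endpoint form an analytic family $\varphi_\mu$, $1<\mu\le\mu_*$, with $\partial_\mu Q(\varphi_\mu)>0$ for $\mu<\mu_*$.
\end{itemize}
\end{theorem}

\begin{proof}
We begin with (iii). For a highest wave and $f_\ell=\ell^{-3/4}\mathbf 1_{[-\ell,\ell]}$, the asymptotics of $\varphi$ and $K$ at the origin give
\[
\lim_{\ell\to0}\ip{\LL f_\ell}{f_\ell}=\frac83\Big(\sqrt{\frac\pi8}-\frac2{\sqrt\pi}\Big)<0,\qquad\ip{\LL f_\ell}{f_{\ell'}}=O\big((\ell'/\ell)^{1/4}\big)\quad(\ell'<\ell).
\]
So $\LL$ is negative definite on the span of three such functions with widely separated scales. This persists for nearby waves, and the span meets $N^\perp$ nontrivially.

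The function $s\mapsto\gamma(\varphi_s)$ is continuous. It is positive for small $s$: for $P=\infty$ by Lemma~\ref{lem:small}, and for $P<\infty$ because Theorem~\ref{thm:known}\,(a) gives $\gamma\to m(2\pi/P)-m(4\pi/P)$. By (iii) and Theorem~\ref{thm:known}\,(b), it has a first zero $s_*$.

Put $\phi=\varphi-[\varphi]$ and $c=\mu-2[\varphi]$. From $\LL\dot\varphi=-\dot\mu\varphi$ we get
\begin{equation}\label{eq:tangent}
\LL\dot\phi=-\dot c\,\phi+\text{const},\qquad\dot I=\ip\phi{\dot\phi}.
\end{equation}
Moreover $\dot\phi\ne0$, since $\LL1\notin\R\varphi$ and $(\dot\varphi,\dot\mu)\neq0$. If $\dot I=0$, then $\dot\phi\perp N$ and $\ip{\LL\dot\phi}{\dot\phi}=0$. In that case $\gamma\le0$, and $\dot c\ne0$ by Lemma~\ref{lem:trans}. Conversely, let $\gamma=0$. By Lemma~\ref{lem:lin}\,(i) the infimum in \eqref{eq:gamma} is attained at some $h$, and $\LL h\in N$. For a suitable constant $\beta$, which is zero if $P=\infty$, we have $\LL(h-\beta)\in\R\varphi$. Thus $h-\beta$ is a multiple of $\dot\varphi$, $h$ is a multiple of $\dot\phi$, and $\dot I=0$.

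It follows that $\varphi_{s_*}$ is the first critical point. The waves with $s<s_*$ lie in a connected one-dimensional manifold on which $I$ is a local coordinate, and hence a global one. Together with Theorem~\ref{thm:criterion}, this proves (i).

For (ii), let $h=\dot\phi-\dot I\phi/\|\phi\|^2\in N^\perp$. By \eqref{eq:tangent}, near $\varphi_{s_*}$,
\[
\ip{\LL h}h=\dot c\,\dot I+O(\dot I^2),\qquad\dot c\ne0 .
\]
This is positive on the stable side. It is therefore negative on the other side if $\dot I$ changes sign.

For (iv), let $\gamma\ge0$ and let $h$ be even with $\LL h=0$. Choose $t$ with $h+t\varphi\perp\varphi$. Then $0\le\ip{\LL(h+t\varphi)}{h+t\varphi}=-t^2\int\varphi^3$, so $t=0$, and $h=0$ by Lemma~\ref{lem:trans}. Hence $\mu$ is a coordinate on a neighborhood of the arc and its endpoint. Both $\mu-1$ and $Q$ are positive and tend to zero as $s\to0$, so they increase together.
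\end{proof}

\section{Asymptotic stability of solitary waves}\label{sec:asymptotic}
From now on $P=\infty$ and $\varphi=\varphi_\mu$, $1<\mu\le\mu_*$. We use the exponential weights and the continuation in a parameter of Pego and Weinstein \cite{PW}, and the monotonicity method of Martel and Merle \cite{MM}. The KdV smoothing effect used in those works is absent here. It is replaced by the following estimate, which will allow us to apply the linear theory in a space of negative order. Let
\[
\kappa_b:=\int|xK'(x)|e^{b|x|/2}dx,\qquad\EE_\theta(v):=\int(\theta W'-\theta'W)|v|^2dx+\CC_\theta(v).
\]
For regular $v$ one has $\EE_\theta(v)=2\re\ip{\A v}{\theta v}$. Call $b\in(0,\pi/4)$ \emph{admissible} if $\kappa_b<\mu$ and $m(2ib)<\mu$. All small $b$ are admissible, and $\varphi$ and its derivatives are then $O(e^{-2b|x|})$.

\begin{lemma}[Damping]\label{lem:damp}
Let $b$ be admissible, and let $\rho$ be $e^{bx}$ or a translate of $(1+e^{-bx})^{-1}$. Then
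\[
|\CC_\rho(v)|\le\kappa_b\int\rho'|v|^2dx,\qquad\EE_{\rho W}(v)\le-c_1\int\rho'|v|^2dx+\KK(v),
\]
where $c_1>0$ and $\KK$ is a compact form on $L^2(\rho'dx)$.
\end{lemma}

\begin{proof}
Since $|\rho''|\le b\rho'$, we have $\rho'(z)\le(\rho'(x)\rho'(y))^{1/2}e^{b|x-y|/2}$ for $z$ between $x$ and $y$. The first claim follows from Young's inequality. Next,
\[
\EE_{\rho W}(v)=-\int\rho'|Wv|^2dx+\mu^{-1}\CC_\rho(Wv)+\KK(v),
\]
where $\KK(v)=\mu\,\CC_\rho(v)-\mu^{-1}\CC_\rho(Wv)-2\CC_{\varphi\rho}(v)$. As a form in $\sqrt{\rho'}v$, $\KK$ has a kernel bounded by $|(x-y)K'(x-y)|e^{b|x-y|/2}$ times a bounded factor. That factor tends to zero as $|x|\to\infty$ with $x-y$ bounded. So $\KK$ is a norm limit of Hilbert--Schmidt forms. The second claim now follows from the first and $\kappa_b<\mu$.
\end{proof}

\subsection*{\sc The linearized flow}
Let $H^k_a:=\{f:e^{ax}f\in H^k\}$ and $L^2_a:=H^0_a$.

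\begin{lemma}[Spectrum]\label{lem:spec}
Let $2a$ be admissible.
\begin{itemize}
\item[(i)] With domain $H^1_a$, the operator $\A$ generates a quasi-compact semigroup on $L^2_a$.
\item[(ii)] In $\re\lambda\ge0$, it has the same eigenvalues and eigenfunctions in $L^2_a$ as in $L^2$.
\item[(iii)] If $\mu<\mu_*$, these eigenvalues are purely imaginary, and the generalized kernel in $L^2_a$ is spanned by $\varphi'$ and $\partial_\mu\varphi$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The transport operator $\partial_xW$ generates a quasi-contractive semigroup. The operator $-\D$ is quasi-dissipative by Lemma~\ref{lem:damp} and has relative bound zero. So $\A$ is a generator. In the inner product with weight $e^{2ax}W$, Lemma~\ref{lem:damp} shows that $\A$ is a compact perturbation of the generator of an exponentially decaying semigroup. Such a perturbation generates a quasi-compact semigroup \cite[Section V.3]{EN}.

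(ii) Let $\Omega(\xi)=\xi(\mu-m(\xi))$. On $\R$ we have $\Omega'\ge\mu-1$. The first estimate of Lemma~\ref{lem:damp} and Plancherel's theorem give $\im\Omega\ge(\mu-\kappa_{2a})\im\xi$ for $0\le\im\xi\le a$. Let $\A f=\lambda f$ in either space. Then $F=2\varphi f\in L^2_a\cap L^2_{-a}$. For $\epsilon>0$, define $f_\epsilon\in L^2\cap L^2_a$ by
\[
\hat f_\epsilon(\xi)=\frac{\xi\hat F(\xi)}{\Omega(\xi)+i(\lambda+\epsilon)},\qquad0\le\im\xi\le a .
\]
The family $f_\epsilon$ is bounded in $L^2_a$, and it converges to $f$ in whichever space contains $f$. So $f\in L^2$ implies $f\in L^2_a$. If $\re\lambda>0$, the family is bounded in $L^2$ too, which gives the converse.

Finally, let $f\in L^2_a$ and $\lambda=i\Omega(\xi_0)$ with $\xi_0\in\R$. Since $\int f\bar F$ is real,
\[
0=\lim_{\epsilon\to0}\im\int f_\epsilon\bar F\,dx=-\frac{\xi_0|\hat F(\xi_0)|^2}{2\Omega'(\xi_0)} .
\]
The smooth function $\xi\hat F$ thus vanishes at $\xi_0$. Hence $f_\epsilon$ is bounded in $L^2$, and $f\in L^2$.

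(iii) Let $\A f=\lambda f$ with $\re\lambda>0$. Pairing with $\varphi$ and with $\LL f$ gives $f\perp\varphi$ and $\ip{\LL f}f=0$. Since $\gamma>0$, $f$ is a multiple of $\varphi'$, and so $f=0$. By (ii), Lemma~\ref{lem:lin}\,(ii) and Theorem~\ref{thm:branch}\,(iv), the kernel is spanned by $\varphi'$. Moreover $\A\partial_\mu\varphi=-\varphi'$. The Jordan chain stops there, because the range of $\A$ is orthogonal to $\varphi$, whereas $\ip{\partial_\mu\varphi}\varphi=\partial_\mu Q>0$.
\end{proof}

Let $\Sigma$ be the set of $\mu\in(1,\mu_*)$ for which $\A$ has a nonzero imaginary eigenvalue in $L^2$. The generator of a quasi-compact semigroup has only finitely many spectral points in $\re\lambda\ge0$. They are isolated eigenvalues of finite multiplicity, and the semigroup decays exponentially on the complementary spectral subspace \cite[Section V.3]{EN}. For $\mu\in(1,\mu_*)\setminus\Sigma$ we conclude that
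\begin{equation}\label{eq:decay}
\|e^{t\A}\Pi f\|_{H^{-1}_a}\le Ce^{-c_2t}\|f\|_{H^{-1}_a},\qquad t\ge0,
\end{equation}
where $c_2>0$ and $\Pi$ is the spectral projection with kernel $\spn(\varphi',\partial_\mu\varphi)$. Indeed, the estimate holds in $L^2_a$. For large $\lambda$, the operator $\lambda-\A$ is an isomorphism $L^2_a\to H^{-1}_a$, since its adjoint has domain $H^1_{-a}$.

\begin{proposition}[Embedded eigenvalues]\label{prop:finite}
The set $\Sigma$ is finite. In particular, it contains no $\mu$ close to $1$.
\end{proposition}

\begin{proof}
First let $\mu$ be close to $1$. We use the weight $\theta=-\varphi'/\varphi$, introduced for KdV in \cite{Ma}. By Lemma~\ref{lem:small} it is bounded, Lipschitz and strictly increasing. So $k(x,y)=-K'(x-y)(\theta(x)-\theta(y))$ is positive and symmetric. From $L\varphi'=W\varphi'$ we get
\[
\int k(x,y)\varphi(y)\,dy=-\theta\D\varphi+\D(\theta\varphi)=-\theta W\varphi'-(W\varphi')'=(\theta W)'\varphi .
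\]
For $g=z\varphi\in H^1$ it follows that
\[
2\re\ip{\LL g'}{\theta g}=\CC_\theta(g)-\int(\theta W)'|g|^2dx=-\frac12\iint k(x,y)\varphi(x)\varphi(y)|z(x)-z(y)|^2dx\,dy .
\]
If $\A f=i\omega f$ with real $\omega\ne0$, then $g=\LL f$ satisfies $\LL g'=i\omega g$, and the left-hand side vanishes. So $g$ is a multiple of $\varphi$, whence $i\omega g=\LL g'=0$ and $f=0$. Thus $\mu\notin\Sigma$.

Now fix $\mu_0\in(1,\mu_*]$ and a small $a$. The operators $\A_\mu\colon H^1_a\to L^2_a$ depend analytically on $\mu$ in a full neighborhood of $\mu_0$. Their eigenvalues in $\re\lambda\ge0$ stay bounded as $\mu\to\mu_0$. Otherwise, normalized eigenfunctions $f_n=\lambda_n^{-1}\A_{\mu_n}f_n$ would tend weakly to zero. This contradicts Lemma~\ref{lem:damp}, because for $\rho=e^{2ax}$ the form $\EE_{\rho W}$ is norm continuous in $\mu$ and is nonnegative at $f_n$.

Surround the eigenvalues of $\A_{\mu_0}$ in $\re\lambda\ge0$ by small circles. For $\mu$ near $\mu_0$, these enclose all eigenvalues of $\A_\mu$ in that half-plane. The enclosed part of $\A_\mu$ has a characteristic polynomial with analytic coefficients \cite[Chapter VII]{Ka}. By Lemma~\ref{lem:spec} it equals $\lambda^2p_\mu(\lambda)$, and for $\mu<\mu_*$ the roots $\lambda_j$ of $p_\mu$ are nonzero with $\re\lambda_j\le0$. The product $\prod_{j,k}(\lambda_j+\overline{\lambda_k})$ is a polynomial in the coefficients of $p_\mu$ and their conjugates, so it is real analytic in $\mu$. For $\mu<\mu_*$ it vanishes exactly when $\mu\in\Sigma$.

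The set of accumulation points of $\Sigma$ is therefore both open and closed in $(1,\mu_*]$. By the first part it is empty, and $\Sigma$ stays away from $1$. Hence $\Sigma$ is finite.
\end{proof}

\subsection*{\sc The nonlinear flow}
Linear waves have group velocity at most $1$, and solitary waves of small $L^2$-norm have speed close to $1$. The natural region of convergence is therefore $x>ct$ with $c>1$.

\begin{theorem}[Asymptotic stability]\label{thm:asymptotic}
Let $\mu_0\in(1,\mu_*)\setminus\Sigma$ and $1<c<\mu_0$. There are $\delta_0,C>0$ with the following property. For every entropy solution with $\delta:=\|u_0-\varphi_{\mu_0}\|\le\delta_0$ there are a speed $\mu_+$ with $|\mu_+-\mu_0|\le C\delta$ and a Lipschitz function $y$ with $y(t)/t\to\mu_+$, such that
\[
\lim_{t\to\infty}\big\|u(t)-\varphi_{\mu_+}(\cdot-y(t))\big\|_{L^2\cap L^\infty(x>ct)}=0 .
\]
\end{theorem}

\begin{proof}
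Fix $c'\in(1,c)$ and an admissible $b$ with $\kappa_b<c'$. Put $a=b/4$, $\rho=(1+e^{-bx})^{-1}$ and
\[
\|v\|_r^2:=\int\rho'(x-r)v^2dx .
\]
In this proof $W$, $\A$ and $\Pi$ refer to $\mu_0$, and dots denote time derivatives.

\smallskip
\noindent{\sc Modulation.}
Choose $\zeta_1,\zeta_2\in C_c^\infty(\R)$ biorthogonal to $\varphi'_{\mu_0}$ and $\partial_\mu\varphi_{\mu_0}$. By Theorem~\ref{thm:criterion} and the implicit function theorem,
\[
u(t,x+y(t))=\varphi_{\mu(t)}(x)+v(t,x),\qquad\ip v{\zeta_j}=0,\qquad\|v\|+|\mu-\mu_0|\le C\delta .
\]
The functions $y$ and $\mu$ are Lipschitz, since $u$ is Lipschitz in $H^{-2}$. By \eqref{eq:close}, $\|v(t)\|_\infty\le\sigma$ for $t\ge1$, where $\sigma\ge\delta$ tends to zero with $\delta$. From now on $t\ge1$. The equation for $v$ is
\begin{equation}\label{eq:v}
v_t=\A v+(nv)_x+f,
\end{equation}
where
\[
n=\dot y-\mu_0-2(\varphi_\mu-\varphi_{\mu_0})-v,\qquad f=(\dot y-\mu)\varphi_\mu'-\dot\mu\,\partial_\mu\varphi_\mu .
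\]
Pairing \eqref{eq:v} with $\zeta_1$ and $\zeta_2$ gives
\begin{equation}\label{eq:mod}
|\dot y-\mu|+|\dot\mu|\le C\sum_j|\ip v{\A^*\zeta_j}|+C\sigma\|v\|_0\le C\|v\|_0 .
\end{equation}
In particular, $\|n\|_\infty\le C\sigma$.

\smallskip
\noindent{\sc Energy estimates.}
In the moving frame, Lemma~\ref{lem:rel} reads
\begin{equation}\label{eq:moving}
\frac d{dt}\int\theta v^2dx\le\int\big(\theta_t+(2\varphi_\mu-\dot y+\tfrac43v)\theta_x-2\varphi_\mu'\theta\big)v^2dx+\CC_\theta(v)+2\int\theta fv\,dx .
\end{equation}
First take $\theta=\rho(x-r(t))$ with $\dot r\ge c'-\mu_0$, so that $\dot r+\dot y\ge c'-C\delta$. We have $\theta+\theta_x\le Ce^{-br_+}e^{b|x|}$, where $r_+=\max(r,0)$. Lemma~\ref{lem:damp}, \eqref{eq:mod} and the decay of $\varphi_\mu$ give, for small $\delta$ and some $c_3>0$,
\begin{equation}\label{eq:mono}
\frac d{dt}\int\rho(x-r)v^2dx+c_3\|v\|_r^2\le Ce^{-br_+}\|v\|_0^2 .
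\end{equation}
Fix $T>1$, and for constant $r$ let $Y_r^2:=\int_1^T\|v\|_r^2\,dt$. By \eqref{eq:mono},
\begin{equation}\label{eq:Yr}
Y_r\le C\delta+Ce^{-br_+/2}Y_0,\qquad r\in\R .
\end{equation}

Next take $\theta=\rho W$. The right-hand side of \eqref{eq:moving} is then at most
\[
\EE_{\rho W}(v)+C\sigma\|v\|_0^2+C(|\dot y-\mu|+|\dot\mu|)\|v\|_0 .
\]
By Lemma~\ref{lem:damp} and the first inequality in \eqref{eq:mod}, this is bounded by a negative multiple of $\|v\|_0^2$ plus a fixed compact form on $L^2(\rho'dx)$. In view of \eqref{eq:compact}, there are finitely many $\psi_j\in C_c^\infty(\R)$ such that
\begin{equation}\label{eq:Y0}
Y_0\le C\delta+C\sum_j\|\ip v{\psi_j}\|_{L^2(1,T)} .
\end{equation}

\smallskip
\noindent{\sc Local decay.}
Let $\chi$ be a translate of a fixed cutoff, with $\chi=1$ for $x\le R$ and $\chi=0$ for $x\ge R+1$. Take $R$ so large that $\chi=1$ on the supports of all $\zeta_j$ and $\psi_j$. Constants below are independent of $R$ and $T$. The function $w=\chi v$ is bounded in $L^2_a$, and it solves
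\[
w_t=\A w+(nw)_x+\chi f+g,\qquad g=-\chi'(W+n)v-[\chi,\D]v,
\]
in $H^{-1}_a$. The kernel of $[\chi,\D]$ vanishes at $(x,x')$ unless $|x-R|$ and $|x'-R|$ are both at most $|x-x'|+1$. Young's inequality therefore gives
\[
\|g\|_{L^2_a}\le Ce^{aR}\|v\|_R .
\]
Summing over unit intervals to the left of $R+1$, we find
\[
\|nw\|_{L^2(1,T;L^2_a)}\le C\sigma e^{aR}\sup_rY_r .
\]
Since $\Pi$ annihilates $\varphi'_{\mu_0}$ and $\partial_\mu\varphi_{\mu_0}$, \eqref{eq:mod} gives
\[
\|\Pi\chi f\|_{L^2_a}\le C\big(\delta+e^{(a-2b)R}\big)\|v\|_0 .
\]
Finally, $\ip w{\zeta_j}=0$ implies $\|w\|_{H^{-1}_a}\le C\|\Pi w\|_{H^{-1}_a}$, and this norm controls $\ip v{\psi_j}=\ip w{\psi_j}$. Duhamel's formula, \eqref{eq:decay}, \eqref{eq:Yr} and \eqref{eq:Y0} now yield
\[
Y_0\le Ce^{aR}\delta+C\big(e^{(a-b/2)R}+\sigma e^{aR}\big)Y_0 .
\]
As $a<b/2$, the last term is absorbed by choosing first $R$ large and then $\delta$ small. Letting $T\to\infty$, we obtain
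\begin{equation}\label{eq:local}
\int_1^\infty\|v(t)\|_0^2\,dt\le C\delta^2 .
\end{equation}

\smallskip
\noindent{\sc Convergence.}
By \eqref{eq:moving} with $\theta=\rho'$, the derivative of $\|v\|_0^2$ is bounded above. With \eqref{eq:local}, this implies $\|v(t)\|_0\to0$. From \eqref{eq:v},
\[
\frac d{dt}\big(Q(\varphi_\mu)+\ip v{\varphi_\mu}\big)=\dot\mu\ip v{\partial_\mu\varphi_\mu}-(\dot y-\mu)\ip v{\varphi_\mu'}+\ip{v^2}{\varphi_\mu'}=O(\|v\|_0^2).
\]
So $Q(\varphi_{\mu(t)})$ converges. Since $\partial_\mu Q>0$, $\mu(t)$ has a limit $\mu_+$, and $y(t)/t\to\mu_+$ by \eqref{eq:mod}.

For almost any $t_0>1$ and all $t>t_0$, integrate \eqref{eq:mono} over $t_0\le\tau\le t$ with
\[
r(\tau)=ct-y(t)+(\mu_0-c')(t-\tau).
\]
If $C\delta<c-c'$, then $r(t_0)\to\infty$ as $t\to\infty$. Hence
\[
\limsup_{t\to\infty}\int\rho\big(x+y(t)-ct\big)v(t,x)^2dx\le C\int_{t_0}^\infty\|v\|_0^2\,d\tau ,
\]
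and the right-hand side tends to zero as $t_0\to\infty$. This proves convergence in $L^2(x>ct-A)$ for every fixed $A$. Uniform convergence on $x>ct$ then follows from Theorem~\ref{thm:point}\,(ii).
\end{proof}

\section{Conclusion}
Wave breaking does not destroy the stability of Whitham waves. Within the class of entropy solutions, nonlinear stability is decided by the sign of $\gamma$ whenever $\gamma\neq0$. The global branch is stable up to the first critical point of the momentum, and all but finitely many of the solitary waves on this arc are asymptotically stable.

Three questions are not settled here. We have not shown that the first critical point is a maximum, although the computations in \cite{CH} indicate this. We have not determined the sign of $\gamma$ on the whole stretch between that point and the nearly highest waves. Finally, we expect the finite set $\Sigma$ to be empty, but have excluded exceptional speeds only at small amplitude.

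\end{document}
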